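# A Tits alternative for endomorphisms of projective space, polarized varieties and surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bell, Huang, Peng and Tucker proved that a finitely generated semigroup of endomorphisms of $\mathbb P^1_{\mathbb C}$ has polynomially bounded growth or contains a free semigroup of rank two. They asked whether this holds in higher dimension. In characteristic zero we prove it for every $\mathbb P^N$, for every semigroup containing a polarized endomorphism, for all Fano and toric varieties, and for all surfaces. When the maps share a polarization, we obtain a dichotomy between virtually abelian structure and uniform exponential growth.

## 1. Introduction

Varieties are irreducible and reduced, over an algebraically closed field of characteristic zero. An *endomorphism* of a projective variety means a finite, equivalently surjective, self-morphism. Some such restriction is needed, since Okniński constructed semigroups of singular matrices of intermediate growth (see [BHPT, §1]).

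Two elements form a *free pair* if they freely generate a free semigroup. If $F$ is a finite generating set of a semigroup $S$, let $F^{\le n}$ be the set of products of at most $n$ generators. We say that $S$ has *polynomial growth* if $|F^{\le n}|=O(n^r)$ for some $r$. We say that $S$ *satisfies the alternative* if it has polynomial growth or contains a free pair.

### Previous results

- Bell, Huang, Peng and Tucker [BHPT] proved the alternative for $\mathbb P^1$ and for abelian varieties. Their Question 5.2 asks whether it extends to higher dimension.
- Beaumont [Be], refining [BHPT], showed that two maps with a common polarization and different preperiodic sets form a free pair. He deduced that on $\mathbb P^1$ exponential growth is uniform. In higher dimension this leaves open the semigroups whose elements share their preperiodic points. On $\mathbb P^1$ these are handled by one-variable rigidity theorems of Levin and Ye.
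- Y. Zhang [Zh, Theorem 1.7] proved the alternative in 2026 for regular polynomial endomorphisms of $\mathbb C^2$. To my knowledge this is the strongest previous result for nonlinear maps of higher-dimensional projective spaces. The case of $\mathbb P^2$ itself was open.

### New results

An endomorphism $h$ is *polarized* if $h^*L\cong L^{\otimes q}$ with $L$ ample and $q\ge2$. More generally, it is *int-amplified* if $h^*H-H$ is ample for some ample $H$.

**Theorem A.** *Let $S$ be a finitely generated semigroup of endomorphisms of a projective variety $X$. Then $S$ has polynomial growth or contains a free pair in each of the following cases.*

1. *Some element of $S$ is int-amplified, for example polarized.*
2. *$X$ is normal and its nef cone is generated by finitely many semiample classes.*
3. *$\dim X\le2$.*

Case 2 includes $\mathbb P^N$, normal varieties of Picard number one, projective toric varieties, Fano manifolds and all Mori dream spaces.

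**Theorem B.** *Let $X$ be a normal complex projective variety of positive dimension and $L$ an ample line bundle. Let $S$ be a finitely generated semigroup of endomorphisms with $s^*L\cong L^{\otimes q_s}$ for all $s\in S$, where some $q_s\geq2$. Exactly one of the following holds.*

1. *Some point has a finite $S$-orbit and a stabilizer that embeds in a virtually abelian group, and $|F^{\le n}|\asymp n^r$ for an integer $r\ge1$.*
2. *There is a constant $c$ such that $F^{\le c}$ contains a free pair for every finite generating set $F$ of $S$.*

Together with the linear case, recalled as (BG) below, this gives:

**Corollary.** *A finitely generated semigroup of endomorphisms of $\mathbb P^N_{\mathbb C}$ has polynomial growth or uniform exponential growth.*

We do not treat positive characteristic, nor arbitrary semigroups in dimension at least three outside cases 1 and 2.

### Method

The starting point is the principle behind Hamann's construction of free submonoids of hyperbolic monoids [Ha, §3]. One lets a monoid act by self-embeddings that need not be invertible, and attaches an attracting direction to an element. A positive ping-pong argument then yields a free pair or forces directions to be fixed.

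We apply this principle to two spaces. On a space of heights the direction is the canonical height, as in [BHPT] and [Be], and a common fixed point gives a finite orbit. On a space of currents the direction is the Green current. We show that a common Green current forces the whole semigroup to be unramified along a suitable finite orbit, even at singular points. A repelling germ then makes the stabilizer linear. These last two steps replace one-variable rigidity.

### Conventions

By the Lefschetz principle we work over $\mathbb C$. Endomorphisms lift to the normalization, so we assume that $X$ is normal of dimension $d\ge1$. We adjoin the identity to $S$ and write $st=s\circ t$. Surjectivity makes $S$ right cancellative.

We use two results on a finite set $F\subset \mathrm{GL}_n(K)$, with $K$ a finitely generated field, which generates a group that is not virtually nilpotent.

- **(OS)** The semigroup generated by $F$ contains a free pair [OS].
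- **(BG)** There is a free pair in $F^{\le c}$, where $c$ depends only on $n$ and $K$ ([BG, Theorem 2.3]; see also [Be]).

Theorem A uses only (OS). Free pairs lift along surjective homomorphisms and anti-homomorphisms. Finitely generated virtually nilpotent groups have polynomial growth.

## 2. Three lemmas on semigroups

**Lemma 1.** *Suppose that $a,b$ lie in a right cancellative monoid and are not a free pair. Then $ua=vb$ for some words $u,v$ in $a,b$, and two distinct words of equal length have the same value. In particular, a submonoid $S$ of a group with no free pair generates the subgroup $S^{-1}S$.*

*Proof.* Take a nontrivial relation and cancel the common suffix. If both remaining words are nonempty, they end in different letters. Otherwise we have, say, $u'a=1$, and then $(bu')a=b$. The words $uavb$ and $vbua$ give the second assertion. The last follows from $ab^{-1}=u^{-1}v$. ∎

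**Lemma 2.** *Let $\pi:X\to X'$ be a finite morphism, equivariant for an action of $S$ on $X'$. If the image of $S$ in $\operatorname{End}(X')$ has polynomial growth, so does $S$.*

*Proof.* The image of $s$ determines $\pi s$. The map $\pi s$ has at most $[\mathbb C(X):\mathbb C(\pi(X))]$ lifts through $\pi$. ∎

For the ping-pong lemma, suppose that $S$ acts by linear pullbacks $s^*$ on real vector spaces $V$ and $\mathcal E$, subject to the following conditions.

- $V$ is finite-dimensional and normed, and each $s^*$ is invertible on $V$.
- $\mathcal B\subset\mathcal E$ is an invariant Banach space on which each $s^*$ is an isometric embedding.
- $\kappa:V\to\mathcal E/\mathcal B$ is linear and equivariant.

Let $\Sigma$ be the set of linear lifts $\sigma:V\to\mathcal E$ of $\kappa$. It is an affine space over $\operatorname{Hom}(V,\mathcal B)$, hence a complete metric space. Put
$$\Phi_s(\sigma)=s^*\circ\sigma\circ(s^*|_V)^{-1},\qquad \ell(s)=\|(s^*|_V)^{-1}\|.$$
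The map $\Phi_s$ is injective and $\ell(s)$-Lipschitz, and $\Phi_{st}=\Phi_t\Phi_s$.

**Lemma 3.** *Suppose $\ell(h^n)\to0$. Then $\Phi_h$ has a unique fixed point $\sigma_h$. If $\Phi_s\sigma_h\ne\sigma_h$, then $h^n,h^ns$ is a free pair whenever $\ell(h^n)\max(1,\ell(s))\le1/4$.*

*Proof.* The first assertion is the contraction principle. Let $\delta>0$ be the distance from $\sigma_h$ to $\Phi_s\sigma_h$. The maps $\Phi_{h^n}$ and $\Phi_{h^ns}$ send the open ball $B(\sigma_h,2\delta)$ into its disjoint subsets $B(\sigma_h,\delta/2)$ and $B(\Phi_s\sigma_h,\delta/2)$.

In a relation between these injective maps, cancel the common prefix. Words with different first letters send the ball to disjoint sets, and no nonempty word is the identity. So the relation is trivial. ∎

## 3. Local models

A *local model* for a finitely generated monoid $S$ consists of the following data.

- A finite $S$-set $\Omega$ with $Sz=\Omega$ for every $z\in\Omega$, and a base point $y\in\Omega$.
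- Complete Noetherian local $\mathbb C$-algebras $(B_z,\mathfrak m_z)$ with residue field $\mathbb C$, for $z\in\Omega$.
- Isomorphisms $s^*:B_{sz}\to B_z$, compatible with composition, such that $s$ is determined by $sy$ and $s^*:B_{sy}\to B_y$.

We regard $s$ as an isomorphism from the formal germ at $z$ to the formal germ at $sz$. The stabilizer $S_y$ generates a group $\Gamma$ of automorphisms of the germ at $y$. Let $\Gamma_j$ be the linear quotient of $\Gamma$ acting on $B_y/\mathfrak m_y^j$. An element of $\Gamma$ is *repelling* if all its eigenvalues on $\mathfrak m_y/\mathfrak m_y^2$ have modulus greater than $1$.

**Proposition 4.**

*(a) For every finite generating set $F$ of $S$, the set $S_y\cap F^{\le2|\Omega|}$ generates $\Gamma$. Moreover, $|F^{\le n}|$ is at most $|\Omega|$ times the size of the corresponding ball of radius $2n$ in $\Gamma$.*

*(b) If every $\Gamma_j$ is virtually nilpotent and $\Gamma$ contains a repelling element, then $\Gamma\cong\Gamma_j$ for large $j$.*

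*(c) If $S$ has no free pair and $\Gamma$ contains a repelling element, then $S$ has polynomial growth.*

*Proof.* (a) Choose words $r_z,t_z$ of length less than $|\Omega|$ with $r_zy=z$ and $t_zz=y$, taking $r_y=t_y=1$. For $s=f_n\cdots f_1$ with $f_i\in F$, put $z_0=y$ and $z_i=f_iz_{i-1}$. As germs at $y$,
$$t_{z_n}s=\gamma_n\cdots\gamma_1,\qquad
\gamma_i=(t_{z_i}f_ir_{z_{i-1}})(t_{z_{i-1}}r_{z_{i-1}})^{-1}.$$
Both parenthesized elements lie in $S_y\cap F^{\le 2|\Omega|}$. The element $s$ is determined by $z_n$ and the germ $t_{z_n}s$. Both assertions follow.

(b) Write $\mathfrak m=\mathfrak m_y$. For $j\ge2$, the map $\gamma\mapsto\gamma^*-1$ embeds the kernel of $\Gamma_{j+1}\to\Gamma_j$ in the additive group
$$W_j=\operatorname{Hom}(\mathfrak m/\mathfrak m^2,\mathfrak m^j/\mathfrak m^{j+1}).$$
Let $a$ be repelling, with eigenvalues $\lambda_i$. Conjugation by $a^*$ induces a linear map $C$ of $W_j$. Its eigenvalues have the form $\lambda_{i_1}\cdots\lambda_{i_j}/\lambda_i$, so they all have modulus greater than $1$ once $j$ is large.

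For such $j$, let $\xi\in W_j$ represent an element of the kernel. Suppose $\Gamma_{j+1}$ has a normal nilpotent subgroup of index $e$ and class at most $c$. Iterated commutators with $a^e$ give $(C^e-1)^c(e\xi)=0$. Hence $\xi=0$. So the kernels of $\Gamma\to\Gamma_j$ are eventually constant. Their intersection is trivial, which proves (b).

(c) By (a) and (OS), every $\Gamma_j$ is virtually nilpotent. Apply (b) and then (a). ∎

## 4. Proof of Theorem A(1)

Let $h\in S$ be int-amplified. Choose a very ample $H$ and $c>1$ such that $h^*H-cH$ is ample. Then $h^{n*}H-c^nH$ is nef, so
$$H^{d-i}\cdot(h^{n*}H)^i\le c^{-n(d-i)}(\deg h)^nH^d. \tag{1}$$
Let $\omega$ be the Fubini–Study form associated with $H$. For $z\in X$ put $B_z=\widehat{\mathcal O}_{X,z}$. This is a domain because $X$ is normal.

### 4.1 A repelling point and the Picard group

The left side of (1) computes the $i$-th dynamical degree of $h$, which is a birational invariant [Da]. So on a resolution of $X$, the topological degree of $h$ exceeds all its other dynamical degrees.

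For such meromorphic maps, repelling periodic points equidistribute towards a probability measure with no mass on proper analytic subsets [DNT, Theorem 1.1]. After replacing $h$ by a power, we may therefore fix a **smooth repelling fixed point $x$ of $h$**.

Let $k\subset\mathbb C$ be a finitely generated field over which $X,S,H,x$ are defined. Put $V=\operatorname{Pic}(X_k)\otimes\mathbb R$. This space is finite-dimensional by the Lang–Néron theorem and the theorem of the base. Each $s^*$ is invertible on $V$, since the norm satisfies $s_*s^*=\deg s$.

**Lemma 5.** *All eigenvalues of $h^*$ on $V$ have modulus greater than $1$. Thus $\ell(h^n)\to0$.*

*Proof.* In the nef order on $N^1(X)_{\mathbb R}$ we have $0\le(h^*)^{-n}H\le c^{-n}H$. Every class lies between two multiples of $H$, so $(h^*)^{-n}\to0$ on $N^1(X)_{\mathbb R}$.

It remains to consider $\operatorname{Pic}^0(X)$. Let $\alpha:X\to A$ be the Albanese morphism and $h_A$ the induced map. The characteristic polynomial of $h_A^*$ on $H^1(A,\mathbb Z)$ annihilates $h^*$ on $\operatorname{Pic}^0(X)=A^\vee$. Its roots are the eigenvalues of $h_A^*$ on holomorphic one-forms and their conjugates.

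Suppose $h_A^*\eta=\lambda\eta$ with $\eta\ne0$. The form $\beta=\alpha^*(i\eta\wedge\bar\eta)$ is nonzero, since $\alpha(X)$ generates $A$. It satisfies $0\le\beta\le C\omega$ for some $C$. By (1),
$$0<(\deg h)^n\!\int\beta\wedge\omega^{d-1}
=|\lambda|^{2n}\!\int\beta\wedge(h^{n*}\omega)^{d-1}
\le C|\lambda|^{2n}c^{-n}(\deg h)^nH^d.$$
Hence $|\lambda|^2\ge c>1$. ∎

### 4.2 Common heights and currents

We use the setting of Lemma 3 twice.

*Heights.* Let $\mathcal E$ be the space of real functions on $X(\bar k)$, and let $\mathcal B$ be the bounded functions with the supremum norm. Moriwaki's heights [Mo] give an equivariant linear map $V\to\mathcal E/\mathcal B$. Heights of ample bundles have the Northcott property: only finitely many points of $X(k)$ have height below a given bound.

*Currents.* Let $\mathcal E$ be the space of $(1,1)$-currents with continuous local potentials. Precisely, these are global sections of the sheaf of continuous real functions modulo real parts of holomorphic functions. They pull back under arbitrary holomorphic maps. Let $\mathcal B=dd^cC^0(X)\cong C^0(X)/\mathbb R$, with norm $\max u-\min u$. The curvature of a continuous metric gives an equivariant linear map $V\to\mathcal E/\mathcal B$.

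In both cases pullback is isometric on $\mathcal B$, by surjectivity. If $S$ has no free pair, Lemma 3 gives a common fixed point in each setting. That is:

**(★)** There are heights $\hat h_D$ and currents $T_D$, representing $D\in V$ and linear in $D$, such that for all $s\in S$,
$$\hat h_D\circ s=\hat h_{s^*D},\qquad s^*T_D=T_{s^*D}.$$

Until §4.5 we assume only (★).

Since $h(x)=x$ and $h^*-1$ is invertible on $V$, we have $\hat h_D(x)=0$ for all $D$. The common zero set of the $\hat h_D$ in $X(k)$ is $S$-invariant, and it is finite by Northcott. So $Sx$ is finite.

Choose a minimal nonempty invariant subset $\Omega\subset Sx$. Then $Sz=\Omega$ for each $z\in\Omega$. The point $x$ need not belong to $\Omega$, and $\Omega$ may contain singular points.

### 4.3 Null discs

The next lemma is the standard normality criterion of Ueda [Ue] and Fornæss–Sibony.

**Lemma 6.** *Let $U$ be a ball, and let $f_n:U\to X$ be holomorphic maps. If $f_n^*T_H=dd^cv_n$ with $v_n$ continuous and uniformly bounded, then $(f_n)$ is a normal family.*

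*Proof.* Write $\omega=T_H+dd^cu$ with $u$ continuous. Embed $X\subset\mathbb P^M$ by $H$, and lift $f_n$ to $\tilde f_n:U\to\mathbb C^{M+1}\setminus\{0\}$. The function $\log\|\tilde f_n\|-v_n-u\circ f_n$ is pluriharmonic. Multiplying $\tilde f_n$ by a holomorphic unit makes it zero. The lifts then take values in a fixed compact subset of $\mathbb C^{M+1}\setminus\{0\}$, and Montel's theorem applies. ∎

A *disc through $z$* is a nonconstant holomorphic map $\gamma:\mathbb D\to X$ with $\gamma(0)=z$. Call it *null* if $\gamma^*T_D=0$ for all $D\in V$.

**Lemma 7.** *No null disc passes through a point of $Sx$.*

*Proof.* Let $\gamma$ be a null disc through $x$. Then $(h^n\gamma)^*T_H=0$, so $(h^n\gamma)$ is normal. In coordinates centred at $x$, write $\gamma(t)=vt^m+O(t^{m+1})$ with $v\ne0$. The coefficient of $t^m$ in $h^n\gamma$ is $(Dh_x)^nv$. This is unbounded, contradicting normality.

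Now let $\gamma$ be a null disc through $w(x)$, with $w\in S$. The map $w$ is open, since it is finite and $X$ is normal. Hence $(x,0)$ is not isolated in the analytic set $\{(p,t):w(p)=\gamma(t)\}$. Parametrizing a curve in this set gives a disc $\gamma'$ through $x$ and a nonconstant map $\tau$ with $w\gamma'=\gamma\tau$. Since $w^*V=V$, the disc $\gamma'$ is null, a contradiction. ∎

### 4.4 The semigroup is unramified along $\Omega$

**Lemma 8.** *Let $g:(X,z)\to(X,z)$ be a holomorphic germ that is not invertible. Then there is a disc $\gamma$ through $z$ such that $g^n\gamma\to z$ uniformly.*

*Proof.* Embed $(X,z)$ in $(\mathbb C^e,0)$ with $e$ minimal, and extend $g$ to a germ $\tilde g$ of $(\mathbb C^e,0)$. If $D\tilde g_0$ were invertible, then $g^*$ would be a surjective endomorphism of a Noetherian ring, hence invertible. So the generalized kernel $E$ of $D\tilde g_0$ is nonzero.

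The strong stable manifold theorem gives a germ of complex submanifold $W$, tangent to $E$, with $\tilde g(W)\subset W$ and $\tilde g^n\to0$ uniformly on $W$. This does not require invertibility. Indeed, take $0<\theta<1$ below the moduli of the nonzero eigenvalues. Then $W$ is obtained by applying the implicit function theorem to the equations $p_{n+1}=\tilde g(p_n)$, in the space of sequences with norm $\sup\theta^{-n}\|p_n\|$.

It suffices to show that $X\cap W$ has positive dimension at $0$.

Consider a local endomorphism of a complete Noetherian local $\mathbb C$-algebra $R$ with residue field $\mathbb C$. Each $R/\mathfrak m^j$ is the direct sum of the stable image and the stable kernel. Passing to the limit gives $R=R'\oplus R''$, where $R'$ is a closed subalgebra and $R''$ is an ideal. Equivariant surjections respect this decomposition.

Apply this to $R=\widehat{\mathcal O}_{\mathbb C^e,0}$. Choose $\varphi_1,\dots,\varphi_b\in R'\cap\mathfrak m$ with independent differentials, where $b=e-\dim E$. They vanish on $W$, because $\tilde g^*$ is nilpotent on the maximal ideal of every finite-order neighbourhood of $0$ in $W$. Since $W$ has codimension $b$, they generate its ideal in $R$.

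Suppose that $0$ is isolated in $X\cap W$. Then $B_z/(\varphi_1,\dots,\varphi_b)$ has finite length. So $B_z$ is finite over the image $R_0$ of $\mathbb C[[\varphi_1,\dots,\varphi_b]]$, and $R_0\subset B_z'$. As $B_z$ is a domain integral over $R_0$, every nonzero ideal meets $R_0$ nontrivially. Therefore $B_z''=0$. But $B_z''$ surjects onto the generalized kernel of $g^*$ on $\mathfrak m_z/\mathfrak m_z^2$, which is nonzero. This is a contradiction. ∎

**Proposition 9.** *Under (★), every $s\in S$ is a local isomorphism at every $z\in\Omega$. Hence the rings $B_z$, $z\in\Omega$, form a local model for $S$.*

*Proof.* First let $g\in S_z$ with $\ell(g)<1$. If $g$ is not invertible at $z$, take $\gamma$ as in Lemma 8. Near $z$ choose potentials $u_D$ of $T_D$, linear in $D$, with $|u_D|\le C\|D\|$. For large $n$,
$$\gamma^*T_D=dd^c\bigl(u_{(g^*)^{-n}D}\circ g^n\gamma\bigr).$$
The potentials on the right tend uniformly to zero. So $\gamma$ is null, contradicting Lemma 7.

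Next let $g\in S_z$ be arbitrary. Choose $t_n$ from a fixed finite subset of $S$ such that $t_nh^n\in S_z$. For large $n$ we have $\ell(gt_nh^n)<1$, so $gt_nh^n$ is invertible at $z$. Then $g$ is invertible on $\mathfrak m_z/\mathfrak m_z^2$, and hence at $z$.

Finally, given $s\in S$, choose $t\in S$ with $tsz=z$. Then $ts$ is invertible at $z$ and $st$ is invertible at $sz$. So $s$ is a local isomorphism at $z$. Since $X$ is irreducible, a morphism is determined by its formal germ. ∎

### 4.5 A repelling germ

Fix $y\in\Omega$ and $w\in S$ with $w(x)=y$. We will use the following fact.

**(C)** If $f:(X,x)\to(X,y)$ is holomorphic and $x$ is isolated in $f^{-1}(y)$, then $f^*:B_y\to B_x$ is injective. Moreover, $(f^*)^{-1}(\mathfrak m_x^j)\subset\mathfrak m_y^2$ for large $j$.

Indeed, $f^*$ is a finite map between domains of the same dimension, so it is injective. The second assertion is Chevalley's lemma on decreasing sequences of ideals in a complete local ring.

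Now suppose that $S$ has no free pair, so that (★) holds. By Lemma 1 there are $u,v\in S$ with $uw=vwh$. Evaluating at $x$ gives $uy=vy$. Choose $t\in S$ returning this point to $y$, and put $a=(tv)^{-1}(tu)\in\Gamma$. Then
$$a\circ w=w\circ h\quad\text{as germs at }x.$$
By (C), the action of $a^*$ on $\mathfrak m_y/\mathfrak m_y^2$ is a subquotient of the action of $h^*$ on some $\mathfrak m_x/\mathfrak m_x^j$. The eigenvalues there are nonempty products of multipliers of $h$ at $x$. So $a$ is repelling, and Proposition 4(c) proves Theorem A(1). ∎

## 5. Proof of Theorem B

Choose $h\in S$ with $q_h\ge2$. Choose $x$ and $k$ as in §4.1, with $L$ and the isomorphisms $s^*L\cong L^{\otimes q_s}$ defined over $k$. The arguments of §§4.2–4.4 apply with $V=\mathbb RL$ and $H$ a multiple of $L$. Now $\ell(s)=1/q_s$.

Suppose (★) fails, so that one of the two spaces $\Sigma$ has no common fixed point. Every generating set $F$ contains some $f$ with $q_f\ge2$, and some $g\in F$ moves $\sigma_f$. By Lemma 3, $f^2,f^2g$ is a free pair. So conclusion 2 holds with $c=3$.

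Suppose (★) holds, and take the local model of Proposition 9. If some $\Gamma_j$ is not virtually nilpotent, conclusion 2 follows from Proposition 4(a) and (BG).

We may therefore assume that every $\Gamma_j$ is virtually nilpotent. Keep the notation $y=w(x)$ and put $T=T_H$. Note that $S_y$ contains elements $g$ with $q_g>1$, for example $th$ for a suitable $t$.

**Step 1: every $g\in S_y$ with $q_g>1$ is repelling.** We rescale at $x$, in the spirit of Levin [Le]. Let $\psi$ be the local inverse of $h$ at $x$. Take a small coordinate ball $U$ about $x$ with $\psi(U)\subset U$, on which $T$ has a bounded potential. Define integers $m_n$ by
$$c_n:=q_g^nq_wq_h^{-m_n}\in(1/q_h,1].$$
They grow linearly in $n$.

The maps $\Theta_n=g^nw\psi^{m_n}:U\to X$ send $x$ to $y$ and satisfy $\Theta_n^*T=c_nT$. By Lemma 6, a subsequence converges to a map $\Theta$ with $\Theta^*T=c_\infty T$ and $c_\infty>0$. A disc in $\Theta^{-1}(y)$ would be null. By Lemma 7, $x$ is isolated in this fibre. Choose $j\ge2$ as in (C) for $\Theta$.

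Suppose $g^*$ has an eigenvalue $\lambda$ on $\mathfrak m_y/\mathfrak m_y^2$ with $|\lambda|\le1$. Lift an eigenvector to a generalized $\lambda$-eigenvector $\varphi\in\mathfrak m_y/\mathfrak m_y^j$. Then $(g^*)^n\varphi$ grows at most polynomially, while $(\psi^*)^{m_n}$ decays exponentially on $\mathfrak m_x/\mathfrak m_x^j$. Hence
$$\Theta_n^*\varphi=(\psi^*)^{m_n}w^*(g^*)^n\varphi\longrightarrow0
\quad\text{in }\mathfrak m_x/\mathfrak m_x^j.$$
So $\Theta^*\varphi=0$ there, and (C) gives $\varphi\in\mathfrak m_y^2/\mathfrak m_y^j$. This is a contradiction.

By Proposition 4, $\Gamma$ is virtually nilpotent and $S$ has polynomial growth.

**Step 2: $\Gamma$ is virtually abelian.** By the Lie–Kolchin theorem, there is a nilpotent subgroup $\Gamma^0$ of finite index that acts triangularly on $\mathfrak m_y/\mathfrak m_y^2$. If $\Gamma^0$ is not abelian, its commutator subgroup contains an element $a\ne1$ that is central in $\Gamma^0$.

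This element acts unipotently on $\mathfrak m_y/\mathfrak m_y^2$, hence on every $B_y/\mathfrak m_y^j$. Elements of $\Gamma$ are convergent germs that multiply $T$ by constants, so $a^*T=T$ near $y$.

Choose $g\in S_y\cap\Gamma^0$ with $q_g>1$. By Step 1, the iterates of its local inverse converge uniformly to $y$ on a neighbourhood of $y$. Shrink $U$ so that $w(U)$ lies in that neighbourhood. For each $n\ge0$ and sufficiently large $m$, the map
$$g^ma^ng^{-m}w:U\to X$$
is defined. It has germ $a^nw$ at $x$, and it pulls $T$ back to $q_wT$. By Lemma 6 these maps form a normal family.

Thus, for $\varphi\in B_y$ and every $j$, the sequence $w^*(a^*)^n\varphi$ is bounded modulo $\mathfrak m_x^j$. By unipotence it is polynomial in $n$, so it is constant. Hence $w^*a^*=w^*$, and (C) gives $a=1$. This is a contradiction.

**Step 3: the growth rate.** Let $\mathbb Z^r$ be a normal subgroup of finite index $e$ in $\Gamma$. We have $r\ge1$ by Step 1. Proposition 4(a) gives $|F^{\le n}|=O(n^r)$.

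By Lemma 1, each element of $\mathbb Z^r$ can be written as $s^{-1}t=(s^e)^{-1}(s^{e-1}t)$ with $s,t\in S_y$. Both $s^e$ and $s^{e-1}t$ lie in $S_y\cap\mathbb Z^r$. So this set contains $r$ independent elements, which gives the matching lower bound. Conclusion 1 holds. The two conclusions are incompatible, since a free pair forces exponential growth. ∎

## 6. Proof of Theorem A(2)

We first need the case of automorphisms. For groups it is a known consequence of the Tits alternative for $\operatorname{Aut}(X)$ [CWZ]. We prove the version for monoids.

**Proposition 10.** *A finitely generated monoid $S\subset\operatorname{Aut}(X)$ with no free pair generates a virtually nilpotent group $G$.*

*Proof.* Take a finitely generated field of definition $k$. Let $K$ be the kernel of the actions of $G$ on $\operatorname{Pic}(X_k)_{\mathbb Q}$ and on $\operatorname{Lie}\operatorname{Aut}^0(X)$. By (OS), $G/K$ is virtually nilpotent.

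Since $\operatorname{Pic}(X_k)$ has finite torsion, $K$ fixes a very ample line bundle. It therefore lies in a linear algebraic group. Let $A$ be the identity component of its Zariski closure. The adjoint action of $A$ is trivial, so $A=\mathbb T\times\mathbb U$, with $\mathbb T$ a torus and $\mathbb U$ a vector group. Both factors are normalized by $G$.

The subgroup $N=K\cap A$ is dense in $A$ and has finite index in $K$. So $G/N$ is virtually nilpotent. It suffices to find a finite-index subgroup of $G$ that acts trivially on $\mathbb T$ and unitriangularly on $\mathbb U$.

Consider the weights of $\mathbb T$ on the tangent spaces at its fixed points in $X$. They form a finite $G$-invariant set. This set spans the rational character space, because fixed points exist and $\mathbb T$ acts faithfully on the tangent space at each of them. So $G$ acts on $\mathbb T$ through a finite group.

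Choose $a_1,\dots,a_l\in N$ whose components $u_i$ span $\mathbb U$. By Lemma 1 there is $s\in S$ with $sa_i\in S$ for all $i$. Let $g\in Ss$, and let $\theta$ denote conjugation by $g^{-1}$ on $\mathbb U$. Both $g$ and $ga_i$ lie in $S$, so two distinct words of equal length in them coincide. We have
$$ga_i^{\epsilon_1}\cdots ga_i^{\epsilon_n}=g^n\prod_{j=1}^n g^{j-n}a_i^{\epsilon_j}g^{n-j}.$$
Thus $P_i(\theta)u_i=0$ for a nonzero polynomial $P_i$ with coefficients in $\{0,\pm1\}$. Every eigenvalue of $\theta$ is therefore an algebraic integer whose conjugates have modulus less than $2$. The same argument applies to all positive powers of $g$. By Kronecker's theorem, the eigenvalues are roots of unity.

The image of $G$ in $\mathrm{GL}(\mathbb U)$ is virtually nilpotent. So a normal subgroup $G_0$ of finite index $e$ acts triangularly. By Lemma 1, each element of $G_0$ equals $p^{-1}p'$ with $p,p'\in Ss$. Multiplying both on the left by $p^{e-1}$, we may take $p,p'\in G_0\cap Ss$. The diagonal characters of $G_0$ therefore take values in the roots of unity. They have finite image, since $G_0$ is finitely generated. ∎

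Now let $X$ be as in Theorem A(2), and suppose that $S$ has no free pair. Let $R_1,\dots,R_m$ be the extremal rays of the nef cone. Each defines a contraction $\pi_i:X\to X_i$ onto a normal variety, with an ample class $H_i$ such that $\pi_i^*H_i\in R_i$.

Each $s^*$ permutes the rays. If $s^*R_i=R_j$, then $\pi_is$ and $\pi_j$ contract the same curves, so $s$ induces a finite surjection $X_j\to X_i$. Thus $S$ acts on $\prod X_i$. The equivariant map $X\to\prod X_i$ is finite, because $\sum\pi_i^*H_i$ is ample.

Let $S_0$ be the submonoid fixing every ray. An element $t\in S_0$ acts on the rational ray $R_i$ by a positive integer $\chi_i(t)$. Let $I=\{i:\chi_i\not\equiv1\}$. This set is $S$-invariant. Indeed, if $s^*R_i=R_j$ and $s^e\in S_0$, then
$$\chi_j(s^{e-1}ts)=\chi_i(t)\chi_j(s^e)\geq\chi_i(t).$$

So $S$ acts on both $Y=\prod_{i\in I}X_i$ and $Z=\prod_{i\notin I}X_i$. A suitable product of elements of $S_0$ has $\chi_i>1$ for all $i\in I$, and is therefore int-amplified on $Y$. On $Z$, a power of each element fixes an ample numerical class, so every element acts as an automorphism.

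Both images of $S$ have polynomial growth, by Theorem A(1) and Proposition 10. Lemma 2 finishes the proof. ∎

## 7. Proof of Theorem A(3)

Curves are covered by Theorem A(2). Let $X$ be a normal surface, and suppose that $S$ has no free pair. By Proposition 10 we may assume that some $f\in S$ is not an automorphism.

We use the structure theory of Nakayama and Meng–Zhang ([MZ, §5, in particular Theorem 5.4]; see also [JXZ, Theorem 1.1]). The surface $X$ is log canonical, so $K_X$ is $\mathbb Q$-Cartier, and one of the following holds.

- **(a)** $K_X$ is pseudo-effective. Every endomorphism is then étale in codimension one. Also, $X$ has a finite cover $X_1$, étale in codimension one, which is an abelian surface or a product of an elliptic curve with a curve of genus at least two.
- **(b)** A power of $f$ is polarized.
- **(c)** $X$ has Picard number two and a finite surjection to $\mathbb P^1\times Y$, for a curve $Y$.
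- **(d)** $X$ has Picard number two and a contraction $\pi:X\to Y$ to a smooth curve, with $-K_X$ relatively ample. A power of $f$ descends to a map of $Y$ of degree greater than one.

Case (b) follows from Theorem A(1). In case (c), the two fibre classes generate the nef cone, so Theorem A(2) applies.

**Case (a).** By purity, $s^{-1}(X_{\rm reg})\to X_{\rm reg}$ is étale for each $s\in S$. Its source is $X_{\rm reg}$ minus a finite set. So $s$ induces an endomorphism, up to conjugacy, of the finitely generated group $\pi_1(X_{\rm reg})$.

The intersection of all subgroups of index at most $\deg(X_1/X)$ has finite index and is preserved by every endomorphism. Let $X'\to X$ be the corresponding normal Galois cover. Every $s$ lifts to $X'$. The monoid $S'$ of all lifts is finitely generated, and the surjection $S'\to S$ has fibres of bounded size.

The monoid $S'$ has no free pair. Otherwise Lemma 1 would give two distinct words $u,v$ of equal length in that pair with the same image in $S$. The $2^n$ elements of $\{u,v\}^n$ would then lie in one fibre, for every $n$.

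The cover $X'$ is finite over $X_1$, so its Albanese morphism is finite. The image of $S'$ on the Albanese variety consists of finite morphisms. It has polynomial growth, by the alternative for abelian varieties [BHPT]. By Lemma 2 so does $S'$, and hence so does $S$.

**Case (d).** If some element of $S$ exchanges the two extremal nef rays, then both are semiample and Theorem A(2) applies. Otherwise every $s\in S$ descends to a map $s_Y$. Its eigenvalues on the two rays are $\deg s_Y$ and $\deg s/\deg s_Y$. The latter is its degree on a general fibre. If this exceeds one for some $s$, then $fs$ is int-amplified and we are done.

So assume that every $s$ has degree one on general fibres. Apply §4 to the image of $S$ on $Y$. We obtain a finite transitive set $\Omega\subset Y$ along which every $s_Y$ is étale. We also obtain $y\in\Omega$ and a group word $a$ in elements of $S_y$ whose multiplier $\lambda$ at $y$ satisfies $|\lambda|>1$.

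For $z\in\Omega$ put $A_z=\widehat{\mathcal O}_{Y,z}$ and $X_z=X\times_Y\operatorname{Spec}A_z$. The map $X\to X\times_{Y,s_Y}Y$ is finite and birational, and its target is normal over the locus where $s_Y$ is étale. So $s$ induces an isomorphism $X_z\to X_{sz}$.

Choose $m$ such that $-mK_X$ is Cartier and relatively very ample. For an integer $n$ set
$$M_z=\bigl(\pi_*\mathcal O_X(-mK_X)\otimes\omega_Y^{\otimes n}\bigr)\otimes A_z,
\qquad B_z=A_z\oplus M_z,\qquad M_z^2=0.$$
Pullback gives compatible isomorphisms $B_{sz}\to B_z$. They determine $s$, because $X_z$ embeds in $\mathbb P(M_z)$. So these rings form a local model for $S$.

The cotangent space of $B_y$ is the direct sum of the cotangent line of $A_y$ and the fibre of $M_y$. The eigenvalues of $a$ on it are $\lambda$ and numbers $\lambda^n\mu_i$, where the $\mu_i\ne0$ do not depend on $n$. For large $n$, the element $a$ is therefore repelling. Proposition 4(c) completes the proof. ∎
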